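\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Lip}{Lip}

\title{Second-order concentration of log-concave measures\\ from the limits of Bayesian detection}
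\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how far a smooth function of an arbitrary log-concave random vector can deviate from its linear part, at every probability level and up to universal constants. Let $X$ be centered and log-concave in $\R^n$, with covariance eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Let $X'$ be an independent copy, and let $\sigma_p$ be the largest $L^p$ norm of a one-dimensional marginal. We prove that for every $p\ge2$,
\[
\sup_{\Lip(\nabla F)\le1}\bigl\|F(X)-\E F(X)-\ip{\E\nabla F(X)}{X}\bigr\|_p
\asymp\|\ip X{X'}\|_p
\asymp\sqrt p\,\Bigl(\sum_{i>p}\lambda_i^2\Bigr)^{1/2}+\sigma_p^2 .
\]
The first term on the right is the same as for a Gaussian vector, although $X$ need not satisfy any log-Sobolev inequality. The Kannan--Lov\'asz--Simonovits (KLS) theorem by itself gives a factor $p$ in place of $\sqrt p$.

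The proof combines a planted-versus-null comparison in the Gaussian additive model with a new entropy inequality for functions with Lipschitz gradient. For every isotropic log-concave $X$ we obtain the following consequences.
\begin{itemize}
\item The thin-shell estimate holds in its optimal form at all scales: $\bigl||X|-\sqrt n\bigr|\ge s$ has probability at most $2\exp(-c\min\{s^2,\ n^{1/4}s^{1/2}+s\})$. The bound provided by the KLS theorem is $2e^{-cs}$.
\item A Hanson--Wright inequality holds with no independence or subgaussian assumption: $\|\ip{AX}X-\tr A\|_p\lesssim\sqrt p\,\|A\|_\HS+\sigma_p^2\|A\|_\op$.
\item Every function with a small Hessian satisfies a Bernstein inequality with a Gaussian main term. This applies to the log-likelihood ratio of the Gaussian additive model with prior $X$.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

Two long-standing questions on log-concave measures were answered this year. The KLS conjecture \cite{KLS} was proved in \cite{SZ,BKL,BaKa}: every isotropic log-concave measure satisfies a Poincar\'e inequality with a universal constant. A dimension-free log-Sobolev inequality for \emph{subgaussian} log-concave measures, conjectured by Bizeul \cite{Bizeul}, was announced by OpenAI \cite{OpenAI}. Li and Zadik \cite{LZ} showed that both inequalities are equivalent to lower bounds for Bayesian estimation under Gaussian noise.

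There is a wide gap between the two statements. The first covers all log-concave measures, but yields only exponential tails. The second yields Gaussian tails, but a single exponential marginal is enough to make it false. For a product of exponential laws we know that this is too pessimistic: by Talagrand's two-level inequality \cite{Tal91}, a function that depends a little on many coordinates has Gaussian tails over a long range. That inequality is proved by tensorization, which is not available for a general log-concave measure. We ask how much of this Gaussian behavior follows from log-concavity alone.

\paragraph{Thin shells} The basic example is the Euclidean norm of an isotropic log-concave vector $X$. Paouris \cite{Paouris} found the correct order of $\Prob(|X|\ge\sqrt n+s)$ for $s\gtrsim\sqrt n$. Gu\'edon and Milman \cite{GM} interpolated between this regime and thin-shell estimates, and proved
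\[
\Prob\bigl(\bigl||X|-\sqrt n\bigr|\ge s\bigr)\le C\exp\bigl(-c\min\{s^3/n,\ s\}\bigr).
\]
Klartag and Lehec \cite{KLthin} settled the scale $s\asymp1$ by showing that $\var(|X|^2)\lesssim n$, and Chen and Klartag \cite{CK} found the sharp constant. Lower deviations were studied by Brazitikos and Milman \cite{BM}. The KLS theorem now gives the bound $2e^{-cs}$ for every $s$. This has the right order at $s\asymp1$ and for $s\gtrsim\sqrt n$. In between it is far from the behavior of the standard examples, which have Gaussian tails at least up to $s=n^{1/6}$.

\paragraph{Quadratic forms and smooth functions} Letwin \cite{Letwin} proved that $\var\ip{AX}X\le8\|A\|_\HS^2$ for every symmetric $A$. For higher moments, the known method is to iterate a functional inequality \cite{AW,BCG}. Iterating the Poincar\'e inequality gives
\begin{equation}\label{eq:old}
\|\ip{AX}X-\tr A\|_p\lesssim p\,\|A\|_\HS+p^2\|A\|_\op .
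\end{equation}
The Gaussian factor $\sqrt p$ in front of $\|A\|_\HS$ is known for independent coordinates \cite{Latala,GSS}, and under a log-Sobolev inequality \cite{AW}, where it comes multiplied by the log-Sobolev constant. To our knowledge, it was not known for general log-concave vectors, even for $A=I_n$.

\subsection{Main contribution}

We answer the question for all functions with a Lipschitz gradient. The answer is two-sided for each individual measure, and it is expressed through a familiar object from Bayesian statistics.

\paragraph{The Bayesian detection task} A statistician receives either the planted observation $Y_t=\sqrt tX+G$, where $G$ is a standard Gaussian vector, or the noise $G$ alone. The $\chi^2$-divergence between these two hypotheses equals $\E e^{t\ip X{X'}}-1$. Thus the second moment method for this task is governed by the \emph{overlap} $\ip X{X'}$ of two independent draws from the prior.

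\subsubsection{The main characterization}

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
For every centered log-concave $X$ and every $p\ge2$, the following quantities agree up to universal constants.
\begin{itemize}
\item[(a)] The largest $L^p$ fluctuation of a function with $1$-Lipschitz gradient around its linear part.
\item[(b)] The $L^p$ norm of the overlap.
\item[(c)] A Gaussian term that depends only on the covariance, plus the square of the largest $L^p$ norm of a one-dimensional marginal.
\end{itemize}
\end{theorem}

In words, at second order a log-concave vector can have heavier tails than a Gaussian only because one of its one-dimensional marginals does. In particular, \eqref{eq:old} holds with $\sqrt p$ in place of its first factor $p$, and with $\sigma_p^2\lesssim p^2$ in place of $p^2$.

\subsubsection{Concentration from detection lower bounds}

To bound the $L^p$ norm of a function, it suffices to bound its mean under every law $\nu$ whose density with respect to the law $\mu$ of $X$ is at most about $e^p$. We do so in three steps.
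\begin{enumerate}[label=(Step~\arabic*),leftmargin=*]
\item We bound the squared Wasserstein distance from $\nu$ to $\mu$ by the $L^p$ norm of the overlap. After truncation, and at a suitable signal-to-noise ratio, the observation laws of both priors are close to pure noise. Both priors are then close to the null-posterior law of \cite{LZ}.
\item We show that the mean of a smooth function changes by no more than a Gaussian term plus this squared distance. Entropy controls the Jacobian of the Brenier displacement from $\mu$ to $\nu$: its small eigenvalues in $\ell_2$ and its large eigenvalues in $\ell_1$. We pair this Jacobian with a matrix field that is bounded both in mean square Hilbert--Schmidt norm and in operator norm.
\item We compute the moments of the overlap. The overlap is itself a smooth function of the pair $(X,X')$, so the first two steps bound it in terms of itself. Rescaling the two copies in opposite directions makes the coefficient of this self-bound small.
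\end{enumerate}

\subsection{Related work and scope}

The null-posterior law, and the plan of deriving functional inequalities from a truncated second moment, come from \cite{LZ}. The entropy bound on the Brenier Jacobian is due to Cordero-Erausquin \cite{CE02,CE17}, who combined it with Poincar\'e inequalities to obtain transport inequalities. Our Step~2 is a large deviation counterpart of the $H^{-1}$ variance inequality of Klartag \cite{K09} and Barthe and Klartag \cite{BK}. Splitting a function at a finite time of the Langevin semigroup is also central in \cite{KL22}. The only recent theorem that we use is the KLS theorem; we do not use \cite{OpenAI}.

Zhang \cite{Zhang} recently proved the comparison of weak and strong moments for all norms. His theorem bounds uncentered moments, and does not control fluctuations around the mean at the scale considered here. The conjecture of Lata{\l}a and Wojtaszczyk \cite{LW} predicts optimal concentration for Lipschitz functions in every norm. We do not prove that conjecture: our test functions have a Lipschitz gradient with respect to a Euclidean structure. Also, our characterization concerns the worst such function, and an individual function can be better concentrated.

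\subsection{Notation}
A probability measure on $\R^n$ is log-concave if it has a density $e^{-V}$ with $V:\R^n\to(-\infty,\infty]$ convex. We write $|\cdot|$ for the Euclidean norm and $\|\xi\|_p=(\E|\xi|^p)^{1/p}$. The letters $c,C,C_1,\dots$ denote positive universal constants. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. The standard results that we use are stated in Appendix~\ref{app}.

\section{Getting started}

Throughout, $X\sim\mu$ is a centered log-concave vector in $\R^n$ and $X'$ is an independent copy. The covariance of $X$ is $\Sigma$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Expectations without a subscript are taken under $\mu$.

\subsection{Concentration parameters}

For $p\ge2$ and $x\in\R^n$, let $N_p(x)=\|\ip x{X'}\|_p$. This is a norm on $\R^n$. We define
\begin{equation}\label{eq:params}
\sigma_p=\max_{|u|=1}N_p(u),\qquad
O_p=\|\ip X{X'}\|_p=\|N_p(X)\|_p,\qquad
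\Delta_p=\sqrt p\Bigl(\sum_{i>p}\lambda_i^2\Bigr)^{1/2}+\sigma_p^2 .
\end{equation}
Two applications of Fact~\ref{fact:borell} give, for $q\ge p\ge2$,
\begin{equation}\label{eq:growth}
N_q\lesssim(q/p)N_p,\qquad O_q\lesssim(q/p)^2O_p .
\end{equation}

\begin{definition}
Let $\cF$ be the class of differentiable $F:\R^n\to\R$ whose gradient is $1$-Lipschitz. For a function $F$ with Lipschitz gradient, its \emph{nonlinear part} is
\[
F^\circ(x)=F(x)-\E F(X)-\ip{\E\nabla F(X)}x .
\]
\end{definition}
Note that $\E F^\circ=0$ and $\E\nabla F^\circ=0$. For a probability measure $\nu$, we write $\nu\le e^q\mu$ if $\dd\nu/\dd\mu\le e^q$. In that case $\KL(\nu\Vert\mu)\le q$. The \emph{transport radius} at level $q$ is
\[
\omega_q=\sup\{W_2(\nu,\mu):\ \nu\le e^q\mu\}.
\]
The next lemma turns bounds on means into bounds on moments.

\begin{lemma}\label{lem:moments}
Let $p\ge2$ and $b>0$, and let $\xi\in L^1(\mu)$. Suppose that $|\E_\nu\xi|\le b(q/p)^2$ for every $q\ge p$ and every $\nu\le e^q\mu$. Then $\|\xi\|_p\le7b$.
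\end{lemma}
\begin{proof}
Each of the two events $\{\pm\xi>b(q/p)^2\}$ has probability less than $e^{-q}$, since otherwise conditioning on it would contradict the assumption. Hence $\Prob(|\xi|>bs^2)\le2e^{-ps}$ for $s\ge1$, and
\[
\E|\xi/b|^p\le1+4p\int_0^\infty s^{2p-1}e^{-ps}\,\dd s
=1+\frac{2\Gamma(2p+1)}{p^{2p}}\le3\cdot4^p\le7^p.\qedhere
\]
\end{proof}

We will also need to know that the $p$ largest eigenvalues are accounted for by $\sigma_p$.

\begin{lemma}\label{lem:top}
For $p\ge2$, we have $\sum_{i\le p}\lambda_i\lesssim\sigma_p^2$.
\end{lemma}
\begin{proof}
Let $P$ be the projection onto the eigenvectors of index at most $p$, and let $G$ be an independent standard Gaussian vector. Conditioning first on $X$ and then on $G$,
\[
\sqrt p\,\|PX\|_p\lesssim\|\ip{PG}X\|_p\le\sigma_p\|PG\|_p\lesssim\sigma_p\sqrt p .
\]
Since $\sum_{i\le p}\lambda_i=\E|PX|^2\le\|PX\|_p^2$, the claim follows.
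\end{proof}

\begin{remark}[Regular measures]\label{rem:regular}
We call $\mu=e^{-V}\dd x$ \emph{regular} if $V$ is smooth and $\alpha I_n\preceq\nabla^2V\preceq\beta I_n$ for some $0<\alpha\le\beta<\infty$. Every centered log-concave measure is a weak limit of centered regular ones, with convergence of all moments. To see this, convolve with a narrow Gaussian, multiply by a wide Gaussian density, and recenter \cite[Section~2]{BKL}. The quantities in \eqref{eq:params} converge along such a sequence. So do $\|F^\circ(X)\|_p$ and $\|\nabla F^\circ(X)\|_2$, because $F$ grows at most quadratically. It therefore suffices to prove Theorems~\ref{thm:main} and~\ref{thm:bernstein} for regular $\mu$.
\end{remark}

For regular $\mu$, let $L=\Delta-\ip{\nabla V}\nabla$ and let $P_s=e^{sL}$ be the Langevin semigroup. Both act on vector fields coordinate by coordinate.

\subsection{Bayesian detection}

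In the Gaussian additive model with prior $\nu$ and signal-to-noise ratio $t>0$, one observes $Y_t=\sqrt tX+G$, where $X\sim\nu$ and $G\sim\gamma_n=\mathcal N(0,I_n)$ are independent. We write $\nu K_t$ for the law of $Y_t$, and $\nu_{t,y}$ for the posterior law of $X$ given $Y_t=y$. Integrating the square of the likelihood ratio against $\gamma_n$ gives the replica formula
\begin{equation}\label{eq:replica}
\KL(\nu K_t\Vert\gamma_n)\le\log\bigl(1+\chi^2(\nu K_t\Vert\gamma_n)\bigr)=\log\iint e^{t\ip x{x'}}\nu(\dd x)\,\nu(\dd x').
\end{equation}
For the prior $\mu$, the posterior $\mu_{t,y}$ is proportional to $e^{\sqrt t\ip yx-t|x|^2/2}\mu(\dd x)$, so it is $t$-strongly log-concave. Following \cite{LZ}, the \emph{null-posterior law} is obtained by feeding pure noise to this posterior:
\[
\widetilde\mu_t=\int\mu_{t,y}\,\gamma_n(\dd y).
\]

\section{Main result: a two-sided characterization}

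\begin{theorem}[Second-order concentration and the overlap]\label{thm:main}
For every centered log-concave $X$ in $\R^n$ and every $p\ge2$,
\[
\sup_{F\in\cF}\|F^\circ(X)\|_p\asymp\|\ip X{X'}\|_p\asymp\sqrt p\Bigl(\sum_{i>p}\lambda_i^2\Bigr)^{1/2}+\sigma_p^2 .
\]
The same holds if the supremum is restricted to quadratic forms in $\cF$.
\end{theorem}

For a given function, the Gaussian term can be replaced by the size of its own gradient.

\begin{theorem}[Bernstein inequality]\label{thm:bernstein}
Let $X$ be centered and log-concave, and let $F$ have a $\kappa$-Lipschitz gradient. Then for every $p\ge2$,
\[
\|F^\circ(X)\|_p\lesssim\sqrt{p\lambda_1}\,\|\nabla F(X)-\E\nabla F(X)\|_2+\kappa\min\{p^2\lambda_1,\ \Delta_p\}.
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:main}. They rest on the following two results, which carry out Steps~1 and~2.

\begin{proposition}[Transport radius]\label{prop:radius}
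For regular $\mu$ and $p\ge2$, we have $\omega_p^2\lesssim O_p$ and $\omega_p^2\lesssim p^2\lambda_1$.
\end{proposition}

\begin{theorem}[Second-order entropy inequality]\label{thm:entropy}
Let $\mu$ be regular, and let $\nu$ have a bounded density with respect to $\mu$. For every $F\in\cF$ and every $\tau>0$,
\begin{equation}\label{eq:entropy}
|\E_\nu F^\circ|\le5\tau\,\KL(\nu\Vert\mu)+\frac3\tau\int_0^\tau\E|P_s\nabla F^\circ|^2\,\dd s+W_2^2(\nu,\mu).
\end{equation}
Moreover,
\begin{equation}\label{eq:S}
\frac1\tau\int_0^\tau\E|P_s\nabla F^\circ|^2\,\dd s\lesssim S(\tau):=\sum_{i=1}^n\lambda_i\min\Bigl\{\frac{\lambda_i}\tau,1\Bigr\}.
\end{equation}
\end{theorem}

Inequality \eqref{eq:entropy} uses only log-concavity, while \eqref{eq:S} uses the KLS theorem. The quantity $S(\tau)$ has a statistical meaning. Up to a factor of $2$ it equals $\sum_i\lambda_i^2/(\lambda_i+\tau)$, the variance explained by the best linear estimator of $X$ from $Y_{1/\tau}$.

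\section{Applications}

In this section $X$ is isotropic and log-concave, so that $\sigma_p\lesssim p$. The proofs are in Section~\ref{sec:apps}.

\subsection{Hanson--Wright inequalities}

\begin{corollary}\label{cor:HW}
Let $A$ be symmetric, with singular values $s_1\ge\dots\ge s_n$. For every $p\ge2$,
\[
\|\ip{AX}X-\tr A\|_p\lesssim\bigl\|\ip{|A|X}{X'}\bigr\|_p
\asymp\sqrt p\Bigl(\sum_{i>p}s_i^2\Bigr)^{1/2}+\max_{|u|=1}\bigl\|\ip{|A|^{1/2}u}X\bigr\|_p^2 ,
\]
and the right-hand side is at most $\sqrt p\,\|A\|_\HS+\sigma_p^2\|A\|_\op$. Consequently, for every $r>0$,
\begin{equation}\label{eq:HWtail}
\Prob\bigl(|\ip{AX}X-\tr A|\ge r\bigr)\le2\exp\Bigl(-c\min\Bigl\{\frac{r^2}{\|A\|_\HS^2},\ \sqrt{\frac r{\|A\|_\op}}\Bigr\}\Bigr).
\end{equation}
\end{corollary}

For $A\succeq0$, the first inequality is a decoupling inequality, valid without independence of the coordinates. The bound \eqref{eq:HWtail} has the same form as the one known for independent subexponential coordinates \cite{GSS}.

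\subsection{Thin shells}

\begin{corollary}\label{cor:shell}
For every $p\ge2$, we have $\bigl\||X|^2-n\bigr\|_p\lesssim\sqrt{pn}+\sigma_p^2$. For every $s>0$,
\[
\Prob\bigl(\bigl||X|-\sqrt n\bigr|\ge s\bigr)\le2\exp\bigl(-c\min\{s^2,\ n^{1/4}s^{1/2}+s\}\bigr).
\]
\end{corollary}

The exponent is $s^2$ for $s\le n^{1/6}$, of order $n^{1/4}s^{1/2}$ for $n^{1/6}\le s\le\sqrt n$, and of order $s$ afterwards. None of the three can be improved for a product of two-sided exponential laws. There the first range is the classical range of moderate deviations for $\sum_iX_i^2$. In the other two, the event occurs when one coordinate exceeds $C(n^{1/4}s^{1/2}+s)$.

\subsection{Likelihood ratios}

\begin{corollary}\label{cor:LR}
Let $0<t\le1$, and let $\ell=\log\frac{\dd(\mu K_t)}{\dd\gamma_n}(Y_t)$ be the log-likelihood ratio under the planted model. Then for every $p\ge2$,
\[
\|\ell-\E\ell\|_p\lesssim t\sqrt{pn}+p^2 .
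\]
\end{corollary}

For a Gaussian prior the left-hand side is of order $t\sqrt{pn}+tp$. Hence, for $p\lesssim(t^2n)^{1/3}$, no isotropic log-concave prior makes the likelihood ratio fluctuate more than the Gaussian prior does, up to a constant.

\section{Proof of the transport bound via the null-posterior law}

In this section we prove Proposition~\ref{prop:radius}. We first show that a prior is close to $\widetilde\mu_t$ when it is close to $\mu$ in entropy and hard to detect.

\begin{lemma}[Distance to the null-posterior law]\label{lem:null}
Let $\nu$ have a bounded density with respect to $\mu$. For every $t>0$,
\[
W_2(\nu,\widetilde\mu_t)\le\sqrt{2/t}\,\Bigl(\sqrt{\KL(\nu\Vert\mu)}+\sqrt{\KL(\nu K_t\Vert\gamma_n)}\Bigr).
\]
\end{lemma}
\begin{proof}
We pass through the mismatched mixture $\rho=\int\mu_{t,y}\,(\nu K_t)(\dd y)$. We have $\nu=\int\nu_{t,y}\,(\nu K_t)(\dd y)$. Convexity of $W_2^2$, Fact~\ref{fact:T2} for the posteriors $\mu_{t,y}$, and the chain rule for relative entropy give
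\[
W_2^2(\nu,\rho)\le\frac2t\int\KL(\nu_{t,y}\Vert\mu_{t,y})\,(\nu K_t)(\dd y)\le\frac2t\KL(\nu\Vert\mu).
\]

Next, we check that the posterior is Lipschitz in the observation. Let $w=W_2(\mu_{t,y},\mu_{t,y'})$. Applying Fact~\ref{fact:T2} in both directions,
\[
tw^2\le\KL(\mu_{t,y}\Vert\mu_{t,y'})+\KL(\mu_{t,y'}\Vert\mu_{t,y})
=\sqrt t\,\ip{y-y'}{\E_{\mu_{t,y}}X-\E_{\mu_{t,y'}}X}\le\sqrt t\,|y-y'|\,w .
\]
Thus $w\le|y-y'|/\sqrt t$. Averaging over an optimal coupling of $\nu K_t$ and $\gamma_n$, and using Fact~\ref{fact:T2} for $\gamma_n$, we get
\[
W_2^2(\rho,\widetilde\mu_t)\le\frac1tW_2^2(\nu K_t,\gamma_n)\le\frac2t\KL(\nu K_t\Vert\gamma_n).
\]
The triangle inequality completes the proof.
\end{proof}

The right-hand side of \eqref{eq:replica} can be infinite for a log-concave prior. We therefore apply it on sublevel sets of the norm $N_q$.

\begin{lemma}[Conditional second moment]\label{lem:pair}
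Let $q\ge2$ and $r>0$. If $\nu,\nu'\le e^q\mu$ are both supported on $\{N_q\le r\}$, then $W_2^2(\nu,\nu')\lesssim r$.
\end{lemma}
\begin{proof}
Let $t=cq/r$, where $c\le1/2$ is a small universal constant. Fix $x$ with $N_q(x)\le r$, and let $\xi=t\ip x{X'}$. Then $\|\xi\|_k\le cq$ for $k\le q$, and Fact~\ref{fact:borell} gives $\|\xi\|_k\le Cck$ for $k>q$. Hence, for $c$ small enough,
\[
\E e^{\xi}\le\sum_{k\le q}\frac{(cq)^k}{k!}+\sum_{k>q}(Cce)^k\le e^{q/2}+1\le e^q .
\]
Since $\nu\le e^q\mu$, formula \eqref{eq:replica} gives $\KL(\nu K_t\Vert\gamma_n)\le2q$. Lemma~\ref{lem:null} then gives $W_2^2(\nu,\widetilde\mu_t)\lesssim q/t\lesssim r$. The same holds for $\nu'$, with the same $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:radius}]
Fix $\nu\le e^p\mu$.

\emph{The bound by the overlap.} We cut $\nu$ into shells, and use a different signal-to-noise ratio on each. Let $r_j=e^{j+2}O_p$ for $j\ge0$. Let $A_0=\{N_p\le r_0\}$, and let $A_j=\{r_{j-1}<N_p\le r_j\}$ for $j\ge1$. By Markov's inequality, $\mu(N_p>r_j)\le e^{-(j+2)p}$. Therefore
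\[
w_j:=\nu(A_j)\le e^{-2j}\quad(j\ge0),\qquad\mu_0:=\mu(\cdot\mid A_0)\le e^p\mu .
\]
For $w_j>0$, let $\nu_j=\nu(\cdot\mid A_j)$ and $q_j=p+\log(1/w_j)$. Both $\nu_j$ and $\mu_0$ are at most $e^{q_j}\mu$. By \eqref{eq:growth}, both are supported on $\{N_{q_j}\le C(q_j/p)r_j\}$. Lemma~\ref{lem:pair} and convexity of $W_2^2$ give
\[
W_2^2(\nu,\mu_0)\lesssim\sum_{j\ge0}w_j\Bigl(1+\log\frac1{w_j}\Bigr)r_j
\le\sum_{j\ge0}e^{-2j}(1+2j)e^{j+2}O_p\lesssim O_p ,
\]
where we used that $w\mapsto w(1+\log(1/w))$ is increasing on $(0,1]$. This bound also applies to $\nu=\mu$, so $W_2^2(\nu,\mu)\lesssim O_p$.

\emph{The bound by $p^2\lambda_1$.} Let $C_P\lesssim\lambda_1$ be the Poincar\'e constant of $\mu$ (Fact~\ref{fact:KLS}). By Fact~\ref{fact:langevin}(ii),
\[
\KL(\nu P_s\Vert\mu)\le\chi^2(\nu P_s\Vert\mu)\le e^{p-2s/C_P}.
\]
Apply Fact~\ref{fact:langevin}(iii) between the consecutive times $0,s_0,s_1,\dots$, where $s_j=C_P(p/2+j)$. This gives
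\[
W_2(\nu,\mu)\le\sqrt{s_0p}+\sqrt{C_P}\sum_{j\ge0}e^{-j}\lesssim p\sqrt{\lambda_1}.\qedhere
\]
\end{proof}

\section{Proof of the second-order entropy inequality}

In this section we prove Theorem~\ref{thm:entropy}. Let $T=\nabla\varphi$ be the Brenier map from $\mu$ to $\nu$, and write
\[
h(x)=T(x)-x,\qquad K=\KL(\nu\Vert\mu),\qquad W^2=W_2^2(\nu,\mu)=\E|h|^2 .
\]
The convex function $\varphi$ is finite on $\R^n$, because $\mu$ has full support.

\subsection{Testing the displacement against a divergence}

\begin{lemma}\label{lem:jacobian}
Let $u:\R^n\to\R^n$ be Lipschitz and of class $C^2$, with $Lu\in L^2(\mu)$. Then
\[
|\E\ip{Lu}h|\le2\sqrt K\,\bigl(\E\|\nabla u\|_\HS^2\bigr)^{1/2}+4K\Lip(u).
\]
\end{lemma}
\begin{proof}
Write the distributional derivative of $h$ as $Dh=M\,\dd x+M^{\mathrm s}$. By Fact~\ref{fact:brenier}, $M$ is symmetric, $I_n+M\succ0$ almost everywhere, and the singular part $M^{\mathrm s}$ is a positive semidefinite matrix measure.

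We first justify integration by parts. Let $\chi_R(x)=\chi(x/R)$, where $\chi$ is a smooth, compactly supported, radially nonincreasing function equal to $1$ near the origin. For every bounded $C^1$ matrix field $U$, the definition of $Dh$ gives
\begin{equation}\label{eq:ibp}
\sum_{i,j}\int\partial_j\bigl(\chi_RU_{ij}e^{-V}\bigr)h_i\,\dd x=-\int\chi_Re^{-V}\ip U{\dd(Dh)}.
\end{equation}
The term containing $\nabla\chi_R$ tends to zero as $R\to\infty$, since $h\in L^2(\mu)$. Take $U=I_n$. The measure $\tr Dh+n\,\dd x$ is nonnegative and $\nabla V\in L^2(\mu)$, so monotone convergence gives
\begin{equation}\label{eq:trace}
\E\ip{\nabla V}h=\E\tr M+\int e^{-V}\dd(\tr M^{\mathrm s}).
\end{equation}
In particular, the measure $e^{-V}Dh$ has finite total variation. We may now take $U=\nabla u$ in \eqref{eq:ibp} and use dominated convergence to get
\begin{equation}\label{eq:pairing}
-\E\ip{Lu}h=\E\ip{\nabla u}M+\int e^{-V}\ip{\nabla u}{\dd M^{\mathrm s}}.
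\end{equation}

Next, we bound the Jacobian by the entropy, as in \cite{CE02,CE17}. Let $f=\dd\nu/\dd\mu$. The change of variables formula in Fact~\ref{fact:brenier} reads
\[
\log f(T(x))=V(T(x))-V(x)-\log\det(I_n+M(x)).
\]
The first three terms are $\mu$-integrable, and hence so is the last. By convexity, $V(T(x))-V(x)\ge\ip{\nabla V(x)}{h(x)}$. Integrating and using \eqref{eq:trace}, we obtain
\[
K\ge\E\tr g(M)+\int e^{-V}\dd(\tr M^{\mathrm s}),\qquad g(z)=z-\log(1+z).
\]
We have $g(z)\ge z^2/4$ for $-1<z\le1$, and $g(z)\ge z/4$ for $z>1$. Split $M=M_1+M_2$ spectrally, with $M_2\succeq0$ carrying the eigenvalues larger than $1$. Then
\[
\E\|M_1\|_\HS^2\le4K,\qquad\E\tr M_2+\int e^{-V}\dd(\tr M^{\mathrm s})\le4K .
\]

Finally, we insert these bounds into \eqref{eq:pairing}. For $M_1$ we use the Cauchy--Schwarz inequality. For $M_2$ and $M^{\mathrm s}$ we use $|\ip UB|\le\|U\|_\op\tr B$, valid for $B\succeq0$, together with $\|\nabla u\|_\op\le\Lip(u)$.
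\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}

\begin{proof}
Let $\theta=\nabla F^\circ$. This is a $1$-Lipschitz vector field with mean zero. Set
\[
v(s)=\E|P_s\theta|^2,\qquad m=\frac1\tau\int_0^\tau v(s)\,\dd s .
\]
By Fact~\ref{fact:langevin}(i), each $P_s\theta$ is $1$-Lipschitz and $v'(s)=-2\E\|\nabla P_s\theta\|_\HS^2\le0$.

\emph{Proof of \eqref{eq:entropy}.} Since $\E_\nu F^\circ=\E[F^\circ(X+h)-F^\circ(X)]$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\E_\nu F^\circ|\le|\E\ip\theta h|+\tfrac12W^2 .
\end{equation}
We split $\theta$ into a divergence and a remainder. Let $u=\int_0^\tau P_s\theta\,\dd s$, so that
\[
\theta=-Lu+P_\tau\theta,\qquad\Lip(u)\le\tau .
\]
The field $Lu$ is Lipschitz, so $u$ is of class $C^2$ by interior elliptic regularity. By symmetry of the semigroup,
\[
\E\|\nabla u\|_\HS^2=\E\ip u{\theta-P_\tau\theta}
=\int_0^\tau\Bigl(v\bigl(\tfrac s2\bigr)-v\bigl(\tfrac{s+\tau}2\bigr)\Bigr)\dd s\le2\tau m .
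\]
Also $v(\tau)\le m$, because $v$ is nonincreasing. We apply Lemma~\ref{lem:jacobian} to $u$ and the Cauchy--Schwarz inequality to the remainder:
\[
|\E\ip\theta h|\le2\sqrt{2\tau Km}+4\tau K+W\sqrt m\le5\tau K+\tfrac52m+\tfrac12W^2 .
\]
Together with \eqref{eq:taylor}, this proves \eqref{eq:entropy}.

\emph{Proof of \eqref{eq:S}.} We work in an eigenbasis of $\Sigma$, and let $C_0\ge1$ be the constant of Fact~\ref{fact:KLS}. Applying that fact to each coordinate of $P_s\theta$ gives
\[
v(s)\le C_0\sum_i\lambda_i\,\E|\partial_iP_s\theta|^2 .
\]
For the indices with $C_0\lambda_i>s$ we use $|\partial_iP_s\theta|\le1$. For the other indices we use $C_0\lambda_i\le s$. Thus
\[
v(s)\le C_0\sum_{i:\,C_0\lambda_i>s}\lambda_i-\frac s2\,v'(s).
\]
Integrate over $[0,\tau]$, and note that $-\int_0^\tau sv'(s)\,\dd s\le\int_0^\tau v(s)\,\dd s=\tau m$. We get
\[
\tau m\le C_0\sum_i\lambda_i\min\{C_0\lambda_i,\tau\}+\tfrac12\tau m ,
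\]
and hence $m\le2C_0^2S(\tau)$.
\end{proof}

\section{Proof of the main characterization}\label{sec:main}

By Remark~\ref{rem:regular}, we assume that $\mu$ is regular. We will use Theorem~\ref{thm:entropy} at the time $\tau_p=\Delta_p/p$. By Lemma~\ref{lem:top},
\begin{equation}\label{eq:tau}
p\,\tau_p+S(\tau_p)\le\Delta_p+\sum_{i\le p}\lambda_i+\frac p{\Delta_p}\sum_{i>p}\lambda_i^2\lesssim\Delta_p .
\end{equation}

\subsection{The upper bound on the overlap}

\begin{proposition}\label{prop:upper}
For $p\ge2$, we have $O_p\lesssim\Delta_p$.
\end{proposition}
\begin{proof}
Write $N=N_p$. We first reduce from $O_p=\|N(X)\|_p$ to the mean of $N$. The norm $N$ is $\sigma_p$-Lipschitz. For $q\ge p$ and $\nu\le e^q\mu$, Proposition~\ref{prop:radius} and \eqref{eq:growth} give
\[
|\E_\nu N-\E N|\le\sigma_p\,\omega_q\lesssim(q/p)\,\sigma_p\sqrt{O_p}.
\]
By Lemma~\ref{lem:moments}, $O_p\le\E N+C\sigma_p\sqrt{O_p}$, and therefore
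\begin{equation}\label{eq:mean}
O_p\le2\,\E N+C^2\sigma_p^2 .
\end{equation}

Next, we realize $\E N$ as the mean overlap under a dependent pair. Consider the half-spaces $H_\pm(x)=\{x':\pm\ip x{x'}\ge N(x)/2\}$. Apply the Paley--Zygmund inequality to $|\ip x{X'}|^p$, and use $N_{2p}\lesssim N_p$. This gives a universal $C_1\ge1$ such that, for each $x$, at least one of $H_\pm(x)$ has $\mu$-measure at least $e^{-C_1p}$. Hence there are a sign $\varepsilon$ and a Borel set $E$ such that
\[
\mu(H_\varepsilon(x))\ge e^{-C_1p}\quad\text{for }x\in E,\qquad\E[N\mathbf 1_E]\ge\tfrac12\E N .
\]
Let $\pi_x=\mu(\cdot\mid H_\varepsilon(x))$ for $x\in E$, and $\pi_x=\mu$ otherwise. Let $\pi(\dd x,\dd x')=\mu(\dd x)\pi_x(\dd x')$. Since $\mu$ is centered,
\begin{equation}\label{eq:pi}
\Bigl|\int\ip x{x'}\,\dd\pi\Bigr|\ge\tfrac14\E N .
\end{equation}

We now rescale the two copies. For a constant $a\ge1$ to be chosen, let $\widehat\mu$ and $\widehat\pi$ be the images of $\mu\otimes\mu$ and $\pi$ under $(x,x')\mapsto(ax,x'/a)$. The measure $\widehat\mu$ is centered and regular on $\R^{2n}$. Its covariance eigenvalues are $a^2\lambda_i$ and $\lambda_i/a^2$, so its function $\widehat S$ from \eqref{eq:S} satisfies $\widehat S\le2a^4S$. Moreover, $\KL(\widehat\pi\Vert\widehat\mu)\le C_1p$.

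The first marginal of $\pi$ is $\mu$. We can therefore couple $\widehat\pi$ with $\widehat\mu$ by moving only the second, contracted, copy. By Proposition~\ref{prop:radius} and \eqref{eq:growth},
\[
W_2^2(\widehat\pi,\widehat\mu)\le\frac1{a^2}\int W_2^2(\pi_x,\mu)\,\mu(\dd x)\le\frac{\omega_{C_1p}^2}{a^2}\le\frac{C_2O_p}{a^2},
\]
where $C_2\ge1$ does not depend on $a$.

The function $F(x,x')=\ip x{x'}$ is unchanged by the rescaling. Its gradient is $1$-Lipschitz, and $F=F^\circ$ under $\widehat\mu$. Apply Theorem~\ref{thm:entropy} to $\widehat\mu$ and $\widehat\pi$ at the time $\tau_p$. With \eqref{eq:tau} and \eqref{eq:pi}, this gives
\[
\tfrac14\E N\le C_3a^4\Delta_p+\frac{C_2O_p}{a^2}.
\]
Choose $a^2=16C_2$ and substitute into \eqref{eq:mean}. We obtain $O_p\le C\Delta_p+O_p/2$. Since $O_p$ is finite, the claim follows.
\end{proof}

\subsection{The lower bounds}

\begin{proposition}\label{prop:lower}
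For $p\ge2$, we have $O_p\gtrsim\Delta_p$.
\end{proposition}
\begin{proof}
We first show that $O_p\ge\sigma_p^2$. Let $u$ be a unit vector with $N_p(u)=\sigma_p$. Set $\xi=\ip u{X'}$ and $y=\sigma_p^{1-p}\,\E[X'|\xi|^{p-2}\xi]$. By H\"older's inequality, $|\ip xy|\le N_p(x)$ for every $x$, so $|y|\le\sigma_p$. Since $\ip uy=\sigma_p$, we must have $y=\sigma_pu$. Thus $N_p(x)\ge\sigma_p|\ip ux|$, and $O_p\ge\sigma_p^2$.

For the other term, let $B$ be obtained from $\Sigma$ by setting the eigenvalues of index at most $p$ to zero, and let $H=\|B\|_\HS$. We may assume that $H>0$. If $H\le\sqrt p\,\|B\|_\op$, then Lemma~\ref{lem:top} gives
\[
\sqrt p\,H\le p\|B\|_\op\le2\sum_{i\le p}\lambda_i\lesssim\sigma_p^2\le O_p .
\]
Otherwise, let $k=\lfloor p/2\rfloor$, and let $Z,Z'\sim\mathcal N(0,B)$ be independent of each other and of $X$. The Cauchy--Schwarz inequality for the tensors $\E X^{\otimes2k}$ and $\E Z^{\otimes2k}$ gives
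\[
\|\ip XZ\|_{2k}^2\le\|\ip X{X'}\|_{2k}\,\|\ip Z{Z'}\|_{2k}.
\]
Conditioning on $X$, the left-hand side is at least $ck\,\E\ip{BX}X=ckH^2$. Gaussian concentration gives $\|\ip Z{Z'}\|_{2k}\lesssim\sqrt k\,H+k\|B\|_\op\lesssim\sqrt k\,H$. Hence $O_p\ge O_{2k}\gtrsim\sqrt p\,H$.
\end{proof}

\begin{proposition}\label{prop:quadratic}
For $p\ge2$, some quadratic form $F\in\cF$ satisfies $\|F^\circ(X)\|_p\gtrsim\Delta_p$.
\end{proposition}
\begin{proof}
A log-concave variable $\xi$ with mean zero and variance one has density at most $1$ (Fact~\ref{fact:borell}). Hence $\Prob(|\xi^2-1|\le1/8)\le1/2$. By scaling, every centered log-concave variable satisfies
\begin{equation}\label{eq:anti}
\E|\xi^2-\E\xi^2|\ge\tfrac1{16}\E\xi^2 .
\end{equation}
Take $\xi=\ip uX$ with $N_p(u)=\sigma_p$. By \eqref{eq:anti},
\[
\sigma_p^2\le\|\xi^2\|_p\le\|\xi^2-\E\xi^2\|_p+\E\xi^2\le17\|\xi^2-\E\xi^2\|_p .
\]
So $F(x)=\ip ux^2/2$ accounts for the term $\sigma_p^2$.

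For the other term, work in an eigenbasis of $\Sigma$. Let $F_\varepsilon(x)=\frac12\sum_i\varepsilon_ix_i^2$, with independent uniform signs $\varepsilon_i$, and let $\zeta_i=|X_i^2-\lambda_i|$. By symmetry of the signs and Jensen's inequality,
\[
\E_\varepsilon\|2F_\varepsilon^\circ(X)\|_p^p=\E_\varepsilon\E\Bigl|\sum_i\varepsilon_i\zeta_i\Bigr|^p\ge\E_\varepsilon\Bigl|\sum_i\varepsilon_i\,\E\zeta_i\Bigr|^p .
\]
We have $\E\zeta_i\ge\lambda_i/16$ by \eqref{eq:anti}. Fact~\ref{fact:hitczenko} now shows that some choice of signs gives $\|F_\varepsilon^\circ(X)\|_p\gtrsim\sqrt p\,(\sum_{i>p}\lambda_i^2)^{1/2}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:bernstein}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} give $O_q\asymp\Delta_q$ for every $q\ge2$. Proposition~\ref{prop:quadratic} gives the lower bound on the supremum.

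For the upper bound, let $F\in\cF$, $q\ge p$ and $\nu\le e^q\mu$. We apply Theorem~\ref{thm:entropy} at the time $\tau_q$, and then use \eqref{eq:tau}, Proposition~\ref{prop:radius} and \eqref{eq:growth}:
\[
|\E_\nu F^\circ|\lesssim q\,\tau_q+S(\tau_q)+\omega_q^2\lesssim\Delta_q+O_q\lesssim(q/p)^2O_p .
\]
Lemma~\ref{lem:moments} gives $\|F^\circ(X)\|_p\lesssim O_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernstein}]
By scaling we may assume that $\kappa=1$. Let $\theta=\nabla F^\circ$. Facts~\ref{fact:KLS} and~\ref{fact:langevin}(ii) give $\int_0^\infty\E|P_s\theta|^2\,\dd s\lesssim\lambda_1\|\theta\|_2^2$. For $q\ge p$ and $\nu\le e^q\mu$, optimizing \eqref{eq:entropy} over $\tau$ therefore gives
\[
|\E_\nu F^\circ|\lesssim\sqrt{q\lambda_1}\,\|\theta\|_2+\omega_q^2 .
\]
By Proposition~\ref{prop:radius}, \eqref{eq:growth} and Proposition~\ref{prop:upper}, we have $\omega_q^2\lesssim(q/p)^2\min\{p^2\lambda_1,\Delta_p\}$. We conclude by Lemma~\ref{lem:moments}.
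\end{proof}

\section{Proofs of the applications}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:HW}]
We may assume that $A\ne0$. The vector $Z=|A|^{1/2}X$ is centered and log-concave in the range of $A$, with covariance $|A|$. On this range, $J=\operatorname{sign}(A)$ is a symmetric isometry, and $\ip{AX}X=\ip{JZ}Z$. The function $F(z)=\ip{Jz}z/2$ belongs to $\cF$, and $2F^\circ(Z)=\ip{AX}X-\tr A$. The moment bounds are now Theorem~\ref{thm:main} for $Z$.

For the tail bound, let $p$ be a small constant multiple of the minimum in \eqref{eq:HWtail}. If $p\ge2$, then $\sigma_p\lesssim p$ shows that the $L^p$ norm is at most $r/e$, and Markov's inequality gives the bound $e^{-p}$. If $p<2$, the right-hand side of \eqref{eq:HWtail} exceeds $1$ once $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shell}]
Take $A=I_n$ in Corollary~\ref{cor:HW}. If $\bigl||X|-\sq{}rt n\bigr|\ge s$, then $\bigl||X|^2-n\bigr|\ge r:=s\max\{s,\sqrt n\}$. It remains to note that $r^2/n\ge s^2$ and $\sqrt r\ge(n^{1/4}s^{1/2}+s)/2$.
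\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LR}]
Let $F=\log\frac{\dd(\mu K_t)}{\dd\gamma_n}$, and let $a(y)=\E_{\mu_{t,y}}X$ be the posterior mean. Differentiating under the integral gives $\nabla F=\sqrt t\,a$ and $\nabla^2F(y)=t\operatorname{Cov}(\mu_{t,y})$. The posterior is $t$-strongly log-concave, so $0\preceq\nabla^2F\preceq I_n$ by the Brascamp--Lieb inequality. The vector $Y_t$ is centered and log-concave, with covariance $(1+t)I_n$, and $\E a(Y_t)=0$. Theorem~\ref{thm:bernstein} for $Y_t$ gives
\[
\|\ell-\E\ell\|_p\lesssim\sqrt{pt\,b}+p^2,\qquad b:=\E|a(Y_t)|^2 .
\]
It remains to show that $b\lesssim tn$. Let $w(x)=\E_Ga(\sqrt t\,x+G)$. Gaussian integration by parts gives $\partial_jw_i(x)=\sqrt t\,\E_G[G_ja_i(\sqrt t\,x+G)]$. By Bessel's inequality, $\E\|\nabla w\|_\HS^2\le tb$. Since $\E w(X)=0$, Fact~\ref{fact:KLS} yields
\[
b=\E\ip X{w(X)}\le\sqrt n\,\|w(X)\|_2\lesssim\sqrt{ntb}.\qedhere
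\]
\end{proof}

\appendix
\section{Background facts}\label{app}

\subsection{Log-concave measures}

\begin{fact}[KLS theorem \cite{SZ,BKL,BaKa}]\label{fact:KLS}
There is a universal $C_0\ge1$ such that every log-concave $\mu$ with covariance $\Sigma$ satisfies $\var_\mu(f)\le C_0\,\E_\mu\ip{\Sigma\nabla f}{\nabla f}$ for all locally Lipschitz $f\in L^2(\mu)$.
\end{fact}
This is \cite[Theorem~1.1]{BKL}, after a linear change of variables.

\begin{fact}[{\cite[Theorem~2.4.6]{BGVV}, \cite[Lemma~5.5]{LV}}]\label{fact:borell}
If $X$ is log-concave, $N$ is a seminorm and $q\ge p\ge1$, then $\|N(X)\|_q\le C(q/p)\|N(X)\|_p$. A real log-concave variable with variance one has density at most $1$.
\end{fact}

\begin{fact}[\cite{Hitczenko}]\label{fact:hitczenko}
Let $\varepsilon_i$ be independent uniform signs, and let $b_i\ge a_i$, where $a_1\ge\dots\ge a_n\ge0$. For $p\ge2$, we have $\|\sum_i\varepsilon_ib_i\|_p\gtrsim\sqrt p\,(\sum_{i>p}a_i^2)^{1/2}$.
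\end{fact}

\subsection{Optimal transport and the Langevin semigroup}

\begin{fact}[Talagrand's inequality \cite{Tal96,OV,CE02}]\label{fact:T2}
If $\eta=e^{-U}\dd x$ is a probability measure and $U(x)-t|x|^2/2$ is convex, then $W_2^2(\nu,\eta)\le(2/t)\KL(\nu\Vert\eta)$ for every probability measure $\nu$.
\end{fact}

\begin{fact}[Brenier, McCann {\cite[Chapters~2 and~4]{Villani}}]\label{fact:brenier}
Let $\mu$ and $\nu$ have densities $\rho_0$ and $\rho_1$ and finite second moments. There is a convex $\varphi$ such that $\nabla\varphi$ pushes $\mu$ to $\nu$ and is optimal for $W_2$. On the interior of its domain, the distributional Hessian of $\varphi$ is a positive semidefinite matrix measure. The density $\nabla^2\varphi$ of its absolutely continuous part satisfies $\rho_0=\rho_1(\nabla\varphi)\det\nabla^2\varphi$, $\mu$-almost everywhere.
\end{fact}

\begin{fact}[\cite{BGL}, {\cite[Lemma~2]{OV}}]\label{fact:langevin}
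Let $\mu$ be regular, with Poincar\'e constant $C_P$. The semigroup $P_s$ is symmetric in $L^2(\mu)$ and has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every Lipschitz vector field $\theta$, we have $\Lip(P_s\theta)\le\Lip(\theta)$ and $\frac{\dd}{\dd s}\E|P_s\theta|^2=-2\E\|\nabla P_s\theta\|_\HS^2$.
\item For every $f\in L^2(\mu)$, we have $\var_\mu(P_sf)\le e^{-2s/C_P}\var_\mu(f)$.
\item If $\nu$ has a bounded density with respect to $\mu$, then $\nu P_s\to\mu$ in $W_2$, and $W_2^2(\nu P_s,\nu P_{s'})\le(s'-s)\KL(\nu P_s\Vert\mu)$ for $0\le s<s'$.
\end{enumerate}
\end{fact}
The Lipschitz bound in (i) holds because two diffusions driven by the same Brownian motion never move apart when $V$ is convex. For (iii), the squared $W_2$-speed of the flow is at most the rate of entropy dissipation, and one applies the Cauchy--Schwarz inequality in time.

\begin{thebibliography}{99}\small
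\bibitem{AW} R.~Adamczak and P.~Wolff. Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. \emph{Probab. Theory Related Fields} 162 (2015).
\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BaKa} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.
\bibitem{BK} F.~Barthe and B.~Klartag. Spectral gaps, symmetries and log-concave perturbations. \emph{Bull. Hellenic Math. Soc.} 64 (2020).
\bibitem{Bizeul} P.~Bizeul. On the log-Sobolev constant of log-concave measures. arXiv preprint, 2023.
\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.
\bibitem{BCG} S.~Bobkov, G.~Chistyakov and F.~G\"otze. Second-order concentration on the sphere. \emph{Commun. Contemp. Math.} 19 (2017).
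\bibitem{BGVV} S.~Brazitikos, A.~Giannopoulos, P.~Valettas and B.-H.~Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. AMS, 2014.
\bibitem{BM} S.~Brazitikos and E.~Milman. Thin-shell implies small-ball deviation via Gaussian tilts. Preprint, 2026.
\bibitem{CK} Y.~Chen and B.~Klartag. Digesting the proof of the sharp thin-shell inequality. arXiv:2607.23307.
\bibitem{CE02} D.~Cordero-Erausquin. Some applications of mass transport to Gaussian-type inequalities. \emph{Arch. Ration. Mech. Anal.} 161 (2002).
\bibitem{CE17} D.~Cordero-Erausquin. Transport inequalities for log-concave measures, quantitative forms, and applications. \emph{Canad. J. Math.} 69 (2017).
\bibitem{GSS} F.~G\"otze, H.~Sambale and A.~Sinulis. Concentration inequalities for polynomials in $\alpha$-sub-exponential random variables. \emph{Electron. J. Probab.} 26 (2021).
\bibitem{GM} O.~Gu\'edon and E.~Milman. Interpolating thin-shell and sharp large-deviation estimates for isotropic log-concave measures. \emph{Geom. Funct. Anal.} 21 (2011).
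\bibitem{Hitczenko} P.~Hitczenko. Domination inequality for martingale transforms of a Rademacher sequence. \emph{Israel J. Math.} 84 (1993).
\bibitem{KLS} R.~Kannan, L.~Lov\'asz and M.~Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13 (1995).
\bibitem{K09} B.~Klartag. A Berry--Esseen type inequality for convex bodies with an unconditional basis. \emph{Probab. Theory Related Fields} 145 (2009).
\bibitem{KL22} B.~Klartag and J.~Lehec. Bourgain's slicing problem and KLS isoperimetry up to polylog. \emph{Geom. Funct. Anal.} 32 (2022).
\bibitem{KLthin} B.~Klartag and J.~Lehec. Thin-shell bounds via parallel coupling. arXiv preprint, 2025.
\bibitem{Latala} R.~Lata{\l}a. Tail and moment estimates for some types of chaos. \emph{Studia Math.} 135 (1999).
\bibitem{LW} R.~Lata{\l}a and J.~O.~Wojtaszczyk. On the infimum convolution inequality. \emph{Studia Math.} 189 (2008).
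\bibitem{Letwin} B.~Letwin. The KLS constant is $O(\log^{1/4}n)$. arXiv:2607.24164.
\bibitem{LZ} S.~Li and I.~Zadik. Functional inequalities from the fundamental limits of Bayesian estimation. arXiv:2611.05831.
\bibitem{LV} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).
\bibitem{OpenAI} OpenAI. A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, 2026.
\bibitem{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173 (2000).
\bibitem{Paouris} G.~Paouris. Concentration of mass on convex bodies. \emph{Geom. Funct. Anal.} 16 (2006).
\bibitem{SZ} Song and Zhang. An $O(1)$ bound for the KLS constant. arXiv:2610.01447.
\bibitem{Tal91} M.~Talagrand. A new isoperimetric inequality and the concentration of measure phenomenon. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1469, Springer, 1991.
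\bibitem{Tal96} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6 (1996).
\bibitem{Villani} C.~Villani. \emph{Topics in Optimal Transportation}. AMS, 2003.
\bibitem{Zhang} H.~Zhang. Weak and strong moments of log-concave measures. arXiv:2611.18867.
\end{thebibliography}
\end{document}
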